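\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Attracting Fatou components and periodic leaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an invariant attracting Fatou component of an automorphism of $\C^2$ need not be biholomorphic to $\C^2$ or to $\C\times\C^*$. This answers a question of Boc Thaler, Bracci and Peters. The component can be the product of $\C$ with the disc, the punctured disc, any annulus, or a Riemann surface of any genus. These examples come from a criterion on the leading term of a map tangent to the identity. In dimension two the criterion detects all components whose orbits converge at the maximal rate without being tangent to a single direction.
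\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a holomorphic automorphism of $\C^n$, $n\ge2$. A {\sl Fatou component} of $F$ is a connected component of the largest open set on which the iterates $F^{\circ m}$ are locally normal. It is {\sl attracting} if it is invariant and the iterates converge on it to a fixed point, which we place at the origin. What is known about the complex structure of such a component depends on the eigenvalues of $dF_0$.

When all eigenvalues lie in the unit disc $\D$, the component is biholomorphic to $\C^n$ \cite{RR}. Ueda \cite{Ue} obtained copies of $\C^2$ at semi-attractive fixed points. For maps tangent to the identity, basins biholomorphic to $\C^n$ were found by Weickert \cite{We} and Hakim (see \cite{AR}), and later by Vivas \cite{Vi}. Stens\o nes and Vivas \cite{SV} found a basin biholomorphic to $\C^2\times\C^*$ in dimension three.

A second model in dimension two came from {\em one-resonant} fixed points, where Bracci and Zaitsev \cite{BZ} had constructed local basins. Bracci, Raissy and Stens\o nes \cite{BRS} showed that such a basin can generate an attracting Fatou component biholomorphic to $\C\times\C^*$, and Reppekus \cite{Re} obtained cycles of these. Boc Thaler, Bracci and Peters \cite[Introduction]{BBP} then posed the following problem: {\em are $\C^2$ and $\C\times\C^*$ the only attracting Fatou components of automorphisms of $\C^2$, up to biholomorphism?}

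Basins whose orbits have no common tangent direction have been studied for other reasons. They appear at dicritical fixed points \cite{Bro} and in Rivi's thesis \cite{Ri}. Abate and Tovena \cite{AT} related the spiralling trajectories of homogeneous vector fields to closed geodesics, a theme that also underlies work of Buff and Raissy on spiralling domains. Closest to our examples, Astorg and Boc Thaler \cite{AB} found spiralling basins for skew products with $2$-jet $(x-x^2,\,y+y^2+bx^2)$, $b>1/4$, and Boc Thaler \cite{BT} extended this beyond skew products. We are not aware that the complex structure of the resulting Fatou components has been determined.

Our purpose is to answer the question of \cite{BBP} in the negative. We start from the idea of \cite{BZ}. There the level sets of a resonant monomial form an invariant foliation of the normal form, the map is parabolic on the space of leaves, and it remains to control the motion along the leaves. We replace the monomial by a homogeneous function, possibly multivalued, and we let the motion along the leaves be {\em periodic} in $\log m$. A piece of a leaf then survives in the limit and becomes a factor of the basin.

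To be precise, suppose that
\begin{equation}\label{F}
F(z)=z+X(z)+O(|z|^{k+2}),
\end{equation}
where $k\ge1$ and $X\not\equiv0$ is a homogeneous polynomial vector field of degree $k+1$. Set
\[
\xi_m(z):=m^{1/k}F^{\circ m}(z),\qquad Z(\xi):=X(\xi)+\xi/k.
\]
In the time $\log m$, the rescaled orbits $\xi_m$ approximately follow the real flow of $Z$. For $T>0$ let $\Per_T$ be the set of points that return to themselves under this flow at time $T$, the zeros of $Z$ included. We call a connected component of $\Per_T$ of dimension $n-1$ a {\sl periodic leaf}. The main theorem reads as follows.

\begin{theorem}\label{main}
Let $F$ be an automorphism of $\C^n$ of the form \eqref{F}, and let $S$ be a periodic leaf. Then
\[
\Omega_S:=\{z\in\C^n:\ \text{the sequence }\xi_m(z)\text{ has an accumulation point in }S\}
\]
is an attracting Fatou component with $0\in\partial\Omega_S$. There is a biholomorphism $\Omega_S\to\C\times S$ conjugating $F$ to $(t,\zeta)\mapsto(t+1,\zeta)$.
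\end{theorem}

Nothing is assumed about the higher order terms. For instance, every automorphism of $\C^2$ with the $2$-jet considered in \cite{AB,BT} has two attracting Fatou components biholomorphic to $\C\times\D$. These are contractible and carry non-constant bounded holomorphic functions. Other choices of $X$ give the following answer to the question of \cite{BBP}.

\begin{corollary}\label{answer}
Let $S$ be the disc, the punctured disc, an annulus $\{r<|t|<1\}$, or a connected component of $\{P=1\}\subset\C^2$, where $P$ is a non-constant homogeneous polynomial. Then some automorphism of $\C^2$ has an attracting Fatou component biholomorphic to $\C\times S$. In particular, uncountably many biholomorphism types occur, and $S$ can have any finite genus.
\end{corollary}

The two known models correspond to $P=x$ and $P=xy$. No orbit of \eqref{F} other than the origin converges to $0$ faster than $m^{-1/k}$. At this rate, Theorem~\ref{main} has a converse in dimension two.

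\begin{theorem}\label{converse}
Let $F$ be an automorphism of $\C^2$ of the form \eqref{F}, and let $V$ be a Fatou component. Suppose that $|F^{\circ m}|=O(m^{-1/k})$ uniformly on a ball $O\subset V$. Then one of the following holds.
\begin{enumerate}
\item $V=\Omega_S$ for a periodic leaf $S$. In this case $V$ is biholomorphic to one of the domains in Corollary~\ref{answer}.
\item The maps $\xi_m$ converge on $O$ to a non-zero constant, so all orbits in $O$ are tangent to the same direction.
\end{enumerate}
\end{theorem}

As in \cite{BRS}, we identify the basin as a fibre bundle and then prove that it is a whole Fatou component. For the second step \cite{BRS} uses invariant discs and the Kobayashi distance. We use the three circles theorem instead.

Section~\ref{s2} collects some classical tools and introduces periodic leaves. In Section~\ref{s3} we put $F$ in normal form near a periodic leaf, and in Section~\ref{s4} we study the dynamics of this normal form. Theorems~\ref{main} and~\ref{converse} are proved in Section~\ref{s5}. Section~\ref{s6} contains the proof of Corollary~\ref{answer} and further examples.

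\section{Periodic leaves}\label{s2}

\subsection{Preliminaries}
Every finite jet can be realized by an automorphism.

\begin{theorem}[\cite{We,Fo}]\label{jets}
Let $n\ge2$ and $l\ge2$. For every germ of biholomorphism $f$ of $(\C^n,0)$ there is an automorphism $F$ of $\C^n$ with $F(z)-f(z)=O(|z|^l)$.
\end{theorem}

We also recall that a non-compact Riemann surface with non-discrete automorphism group is biholomorphic to $\C$, $\C^*$, $\D$, $\D^*$ or an annulus \cite[Chapters IV and V]{FK}. Finally, we need a form of Hadamard's three circles theorem.

\begin{lemma}\label{circles}
For all $a,\delta>0$ there is $\eta\in(0,1)$ with the following property. Let $g_m$ be $\C^n$-valued maps, holomorphic near a closed ball $\overline{B(q,2r)}$. Suppose that $g_m=O(m^a)$ on this ball and $g_m=O(m^{-\delta})$ on each compact subset of $B(q,r)$. Then $g_m=O(m^{-\delta/2})$ on $B(q,(1+\eta)r)$.
\end{lemma}

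\begin{proof}
Apply the three circles theorem on the complex lines through $q$, with radii $(1-\eta)r$, $(1+\eta)r$ and $2r$. It gives $g_m=O(m^{-\theta\delta+(1-\theta)a})$ on the middle ball, where $\theta=\log\frac2{1+\eta}\big/\log\frac2{1-\eta}$. Since $\theta\to1$ as $\eta\to0$, any small $\eta$ will do.
\end{proof}

\subsection{The rescaled vector field}
Let $\Phi_\tau$ be the local flow of $Z$. Euler's identity gives $[Z,X]=X$. Hence
\begin{equation}\label{frame}
d\Phi_\tau(X)=e^{-\tau}X\circ\Phi_\tau,\qquad d\Phi_\tau(Z)=Z\circ\Phi_\tau .
\end{equation}
The points whose trajectory exists on $[0,T]$ form an open set, on which $\Phi_T$ is holomorphic. The set $\Per_T=\{\Phi_T=\id\}$ is an analytic subset of this open set. Its connected components are therefore open and closed in $\Per_T$.

\begin{definition}
A {\sl periodic leaf} is a connected component of $\Per_T$, for some $T>0$, that has dimension $n-1$ at one of its points.
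\end{definition}

\begin{example}\label{ex}
Let $X=(-x^2,\,y^2+bx^2)$ with $b>1/4$, so that $Z=(x-x^2,\,y^2+y+bx^2)$. Periodic points have $x=0$ or $x=1$. On the line $x=1$ the flow of $\dot y=y^2+y+b$ is an elliptic group of M\"obius maps, of period $T=2\pi/\sqrt{4b-1}$. Exactly the real points reach infinity. Thus the half-planes $\{x=1,\ \pm\Im y>0\}$ are periodic leaves.
\end{example}

\begin{lemma}\label{leaf}
A periodic leaf $S$ is a Stein manifold of dimension $n-1$, embedded in $\C^n\setminus\{0\}$ as a locally closed submanifold. The field $X$ is transverse to $S$ at every point. The field $Z$ is tangent to $S$, and its real flow is an action of $\R/T\Z$ on $S$.
\end{lemma}

\begin{proof}
Since $d\Phi_T(0)=e^{T/k}\id$, the origin is isolated in $\Per_T$, so $0\notin S$. Let $\xi\in S$. Then $X(\xi)\ne0$, for otherwise $\Phi_\tau(\xi)=e^{\tau/k}\xi$. By \eqref{frame}, the differential of $\Phi_T-\id$ sends $X(\xi)$ to $(e^{-T}-1)X(\xi)\ne0$. So, near $\xi$, the set $\Per_T$ lies in a connected smooth hypersurface transverse to $X$. By the identity principle, it either fills this hypersurface or has dimension less than $n-1$ at all nearby points. As $S$ is connected, the first alternative holds everywhere. The real flow preserves each component of $\Per_T$, which gives the claims about $Z$.

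For $C>0$ let $S_C:=\{\xi\in S:|\Phi_\tau(\xi)|\le C\text{ for all }\tau\in\R\}$. A limit of $T$-periodic trajectories bounded by $C$ is again such a trajectory, and $S$ is closed in $\Per_T$. Hence $S_C$ is compact. Every compact subset of $S$ lies in some $S_C$, and so does its holomorphic hull, because the maps $\Phi_\tau$ are holomorphic on $S$. Thus $S$ is holomorphically convex, and therefore Stein.
\end{proof}

\begin{remark}\label{types}
Let $n=2$. If $Z\not\equiv0$ on $S$, then $S$ has a non-trivial circle action, so it is $\C$, $\C^*$, $\D$, $\D^*$ or an annulus. If $Z\equiv0$ on $S$, then $X(\xi)=-\xi/k$ is transverse to $S$. The cone over $S$ is then open, and $X$ is radial on it. Hence $X(\xi)=-P(\xi)\xi/k$ for a homogeneous polynomial $P$ of degree $k$, and $S$ is a component of $\{P=1\}$. In both cases $S$ is on the list of Corollary~\ref{answer}.
\end{remark}

\section{Normal form near a periodic leaf}\label{s3}

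Fix a periodic leaf $S\subset\Per_T$. Let $\mathcal D$ be the set of pairs $(U,\zeta)\in\C\times S$ such that $\Re U>0$ and $\Phi_{ib}(\zeta)$ exists in $S$ for all $b$ between $0$ and $\arg U$. This is an open neighborhood of $(0,\infty)\times S$. It is invariant under $U\mapsto U+t$ and $U\mapsto tU$ for $t>0$. On $\mathcal D$ we define the holomorphic map
\[
\Theta(U,\zeta):=U^{-1/k}\,\Phi_{\log U}(\zeta),\qquad \Phi_{\log U}:=\Phi_{\log|U|}\circ\Phi_{i\arg U}.
\]
The homogeneity of $X$ and the periodicity of the flow give
\begin{equation}\label{theta}
\frac{\partial\Theta}{\partial U}=X\circ\Theta,\qquad \Theta(e^TU,\zeta)=e^{-T/k}\,\Theta(U,\zeta),\qquad \Theta(1,\zeta)=\zeta .
\end{equation}

\begin{lemma}
The map $\Theta$ is a biholomorphism onto an open subset of $\C^n$.
\end{lemma}

\begin{proof}
Put $\xi=\Phi_{\log U}(\zeta)$. The derivatives of $\Theta$ in $\zeta$ span $T_\xi S$, and $\partial\Theta/\partial U=U^{-1-1/k}X(\xi)$. So $\Theta$ is a local biholomorphism by Lemma~\ref{leaf}.

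Suppose that $\Theta(U,\zeta)=\Theta(U',\zeta')$. Following the flow of $X$, we get $\Theta(U+t,\zeta)=\Theta(U'+t,\zeta')$ for all $t>0$. For $t=e^{jT}$, $j\in\mathbb N$, this reads
\[
\Theta(1+e^{-jT}U,\zeta)=\Theta(1+e^{-jT}U',\zeta').
\]
Letting $j\to\infty$ gives $\zeta=\zeta'$. Local injectivity at $(1,\zeta)$ then gives $U=U'$.
\end{proof}

Let $G:=\Theta^{-1}\circ F\circ\Theta$, wherever this is defined. Distances between points of $S$ are measured in $\C^n$.

\begin{proposition}\label{normal}
For every compact set $K\subset S$ there are $\eps,R,C>0$ such that $G(U,\zeta)=(U_1,\zeta_1)$ is defined for $|U|\ge R$, $|\arg U|\le\eps$, $\zeta\in K$, and satisfies
\[
|U_1-U-1|\le C|U|^{-1/k},\qquad |\zeta_1-\zeta|\le C|U|^{-1-1/k}.
\]
\end{proposition}

\begin{proof}
Choose $\eps$ so that the compact set $K':=\{1\le|U'|\le e^T,\ |\arg U'|\le\eps\}\times K$ lies in $\mathcal D$. Write $U=U'/h$ with $(U',\zeta)\in K'$ and $h=e^{-jT}$, $j\in\Z$. Then $h$ is comparable to $1/|U|$. By \eqref{theta}, $\Theta(U,\zeta)=h^{1/k}z'$ with $z'=\Theta(U',\zeta)$. From \eqref{F} and \eqref{theta},
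\[
h^{-1/k}F(h^{1/k}z')=z'+hX(z')+O(h^{1+1/k})=\Theta(U'+h,\zeta)+O(h^{1+1/k}).
\]
The map $\Theta^{-1}$ is defined and Lipschitz near the compact set $\Theta(K')$. So, for small $h$, the right-hand side equals $\Theta(U'',\zeta_1)$ with $U''=U'+h+O(h^{1+1/k})$ and $\zeta_1=\zeta+O(h^{1+1/k})$. Multiplying by $h^{1/k}$ and using \eqref{theta} again, we obtain the claim with $U_1=U''/h$.
\end{proof}

\begin{remark}
The function $u=1/U$ plays the role of the resonant monomial in \cite{BZ}. Its level sets are open pieces of the dilates $u^{1/k}S$, and $u\circ F=u-u^2+O(|u|^{2+1/k})$.
\end{remark}

\section{Dynamics of the normal form}\label{s4}

Set $\delta:=1/(2k)$ and $H(R,\eps):=\{U\in\C:|\arg(U-R)|<\eps\}$.

\begin{lemma}\label{orbits}
For every compact set $K\subset S$ there are $\eps\in(0,\pi/4)$ and $R_0,C\ge1$ with the following property. If $R\ge R_0$ and $(U,\zeta)\in H(R,\eps)\times K$, then all iterates $(U_m,\zeta_m):=G^{\circ m}(U,\zeta)$ are defined and $U_m\in H(R,\eps)$. The points $\zeta_m$ stay in a fixed compact subset of $S$ and converge to a point $\zeta_\infty$, and
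\[
|U_m-U-m|\le Cm^{1-\delta},\qquad|\zeta_m-\zeta_\infty|\le C(R+m)^{-1/k}.
\]
\end{lemma}

\begin{proof}
Since $S$ is locally closed, $K_r:=\{\zeta\in S:\operatorname{dist}(\zeta,K)\le r\}$ is compact for some $r>0$. Apply Proposition~\ref{normal} to $K_r$, with $\eps<\pi/4$. Take $R_0$ larger than the radius given there, and so large that
\[
CR_0^{-1/k}<\tfrac12\sin\eps,\qquad C\sum_{j\ge0}(R_0+j/2)^{-1-1/k}<r .
\]
By induction, $U_m\in H(R,\eps)$, $\Re U_m\ge R+m/2$ and $\zeta_m\in K_r$. Both estimates follow by summing the errors in Proposition~\ref{normal} and enlarging $C$.
\end{proof}

\begin{lemma}\label{basin}
The set $\Omega_S$ is open and $F(\Omega_S)=\Omega_S$. It contains the sets $\Theta(H(R_0,\eps)\times K)$ of Lemma~\ref{orbits}. There is a holomorphic map $\psi\colon\Omega_S\to S$ with $\psi\circ F=\psi$ such that, locally uniformly on $\Omega_S$ and for large $m$,
\begin{equation}\label{coords}
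F^{\circ m}=\Theta(U_m,\zeta_m),\qquad U_m=m+O(m^{1-\delta}),\qquad\zeta_m=\psi+O(m^{-\delta}),
\end{equation}
and
\begin{equation}\label{asym}
\xi_m=\Phi_{\log m}\circ\psi+O(m^{-\delta}).
\end{equation}
\end{lemma}

\begin{proof}
Invariance follows from $\xi_m\circ F=(\frac m{m+1})^{1/k}\xi_{m+1}$.

Suppose that an orbit enters $\Theta(H(R_0,\eps)\times K)$. Then Lemma~\ref{orbits} gives \eqref{coords} with $\psi=\zeta_\infty$. By periodicity, the maps $\Phi_\tau$, $\tau\in\R$, are uniformly Lipschitz on compact subsets of $S$. Hence \eqref{asym} follows from $\xi_m=(m/U_m)^{1/k}\Phi_{\log U_m}(\zeta_m)$. In particular, the orbit lies in $\Omega_S$.

Conversely, let $\xi_{m_j}(z)\to\xi\in S$. After extracting a subsequence, $\log m_j=l_jT+\tau_j$ with $l_j\in\Z$ and $\tau_j\to\tau$. Then
\[
e^{l_jT/k}F^{\circ m_j}(z)\longrightarrow e^{-\tau/k}\xi=\Theta(e^\tau,\Phi_{-\tau}(\xi)).
\]
Therefore $F^{\circ m_j}(z)=\Theta(e^{l_jT}U'_j,\zeta'_j)$ for large $j$, with $U_j'\to e^\tau$ and $\zeta_j'\to\Phi_{-\tau}(\xi)$. Let $K\subset S$ be a compact neighborhood of $\Phi_{-\tau}(\xi)$. For large $j$ the point $F^{\circ m_j}(z)$ lies in the open set $\Theta(H(R_0,\eps)\times\operatorname{int}K)$. So a whole neighborhood of $z$ lies in $\Omega_S$, and the estimates are uniform near $z$. The limit $\psi=\lim\zeta_m$ is thus holomorphic, and it is clearly $F$-invariant.
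\end{proof}

\begin{proposition}\label{product}
There is a holomorphic function $\varphi$ on $\Omega_S$ such that $\varphi\circ F=\varphi+1$ and $(\varphi,\psi)\colon\Omega_S\to\C\times S$ is a biholomorphism.
\end{proposition}

\begin{proof}
We first construct $\varphi$ over a neighborhood of a given point of $S$. Choose a chart of $S$ centered at this point and identified with $B_4$, where $B_r\subset\C^{n-1}$ is the ball of radius $r$. Apply Lemma~\ref{orbits} to $K=\overline{B_3}$, and put $H:=H(R,\eps)$ with $R$ large.

On $H\times B_3$ the difference $\psi(\Theta(U,\zeta))-\zeta$ is $O(R^{-1/k})$. By the Cauchy estimates, its derivative in $\zeta$ has norm at most $1/2$ on $\overline{B_2}$. By the contraction principle, for each $(U,b)\in H\times B_1$ there is a unique $\sigma(U,b)\in B_2$ with $\psi(\Theta(U,\sigma(U,b)))=b$, and $\sigma$ is holomorphic. The map
\[
\Sigma(U,b):=\Theta(U,\sigma(U,b))
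\]
is injective, hence a biholomorphism of $H\times B_1$ onto an open subset of $\psi^{-1}(B_1)$. The invariance of $\psi$, Lemma~\ref{orbits} and the uniqueness of $\sigma$ give
\[
F(\Sigma(U,b))=\Sigma(f_b(U),b),\qquad f_b(U)=U+1+O(|U|^{-1/k}),
\]
where $f_b\colon H\to H$ depends holomorphically on $b$.

Let $H':=H(R',\eps/2)$ with $R'\ge2R$. The distance from $U\in H'$ to $\partial H$ is at least $\frac12|U|\sin(\eps/2)$. Hence $f_b'(U)=1+O(|U|^{-1-1/k})$ on $H'$, uniformly in $b$ and $R'$. For $R'$ large, $f_b(H')\subset H'$ and the products $(f_b^{\circ m})'$ converge uniformly on $H'\times B_1$ to a function within $1/2$ of $1$. Fix $U^0\in H'$. Integrating along segments, we see that
\[
\varphi_b(U):=\lim_{m\to\infty}\big(f_b^{\circ m}(U)-f_b^{\circ m}(U^0)\big)
\]
exists, is holomorphic in $(U,b)$, and satisfies $|\varphi_b'-1|\le1/2$. Since $H'$ is convex, $\varphi_b$ is injective. Moreover $\varphi_b\circ f_b=\varphi_b+1$, because $f_b^{\circ(m+1)}(U^0)-f_b^{\circ m}(U^0)\to1$. In particular $\varphi_b(f_b^{\circ m}(U^0))=m$. The distance from $f_b^{\circ m}(U^0)=m+o(m)$ to $\partial H'$ tends to infinity. It follows that $\varphi_b(H')$ contains discs centered at $m$ whose radii tend to infinity.

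By \eqref{coords}, every $z\in\psi^{-1}(B_1)$ satisfies $F^{\circ m}(z)=\Sigma(U,b)$ with $U\in H'$ for all large $m$. Set $\varphi(z):=\varphi_b(U)-m$. This does not depend on $m$, it is holomorphic, and $\varphi\circ F=\varphi+1$. The map $(\varphi,\psi)\colon\psi^{-1}(B_1)\to\C\times B_1$ is injective because $F$ and the $\varphi_b$ are. It is surjective because $F$ is, and because every $t\in\C$ satisfies $t+m\in\varphi_b(H')$ for large $m$. So it is a biholomorphism.

On a common fibre of $\psi$, two such local functions differ by an automorphism of $\C$ commuting with $t\mapsto t+1$, that is, by a translation. Their differences thus form a holomorphic additive cocycle on $S$. As $S$ is Stein, $H^1(S,\mathcal O)=0$. After adding suitable holomorphic functions of $\psi$, the local functions glue to the required $\varphi$.
\end{proof}

\section{Dynamics of automorphisms tangent to the identity}\label{s5}

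\subsection{The basin is a Fatou component}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{basin} and Proposition~\ref{product}, $\Omega_S$ is a non-empty invariant domain on which $F^{\circ m}\to0$ locally uniformly. Since $0\notin\Omega_S$, we have $0\in\partial\Omega_S$. Let $V$ be the Fatou component containing $\Omega_S$. Every limit of iterates on $V$ vanishes on $\Omega_S$, and hence on $V$. So $F^{\circ m}\to0$ locally uniformly on $V$. It remains to prove that $V=\Omega_S$.

Suppose not. Choose $q\in\Omega_S$ so close to a point of $V\cap\partial\Omega_S$ that $\overline{B(q,2r)}\subset V$, where $r:=\operatorname{dist}(q,\partial\Omega_S)$. For $m\ge e^T$ put
\[
m_*:=\lfloor e^{-T}m\rfloor,\qquad g_m:=\xi_m-\xi_{m_*}.
\]
Since $\log m-\log m_*=T+O(1/m)$, \eqref{asym} gives $g_m=O(m^{-\delta})$ on compact subsets of $B(q,r)$. On $\overline{B(q,2r)}$ we have $g_m=O(m^{1/k})$. By Lemma~\ref{circles}, $g_m=O(m^{-\delta/2})$ on a larger ball $N:=B(q,(1+\eta)r)$. The integers $m,m_*,(m_*)_*,\dots$ decrease geometrically until they fall below $e^T$. Summing the corresponding terms $g$, we find that the sequence $\xi_m$ is uniformly bounded on $N$.

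By \eqref{asym} and Vitali's theorem, for every $\tau\in\R$ the limit
\[
h_\tau:=\lim_{j\to\infty}\xi_{\lfloor e^{\tau+jT}\rfloor}
\]
exists on $N$, and $h_\tau=\Phi_\tau\circ\psi$ on $B(q,r)$. The maps $h_\tau$ are uniformly bounded. So, by Vitali's theorem again, they depend continuously on $\tau$ in the topology of locally uniform convergence on $N$. The identities
\[
h_\tau=h_0+\int_0^\tau Z\circ h_s\,ds,\qquad h_T=h_0
\]
hold on $B(q,r)$, and therefore on $N$. They say that $h_0(N)\subset\Per_T$. The set $h_0(N)$ is connected and meets the component $S$, so it lies in $S$. Hence $N\subset\Omega_S$, which contradicts the choice of $r$.
\end{proof}

\subsection{Components with maximal rate of convergence}

\begin{proof}[Proof of Theorem~\ref{converse}]
The origin is not in $O$, since $dF_0^{\circ m}=\id$ does not tend to zero. For $z\in O$ let $L=L(z)$ be the compact set of accumulation points of $\xi_m(z)$. If some $L(z)$ meets a periodic leaf $S$, then (1) holds by Theorem~\ref{main} and Remark~\ref{types}. We assume from now on that this never happens.

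\smallskip
{\em Step 1: first properties of $L$.} Near the origin, \eqref{F} gives $|F(w)|^{-k}\le|w|^{-k}+C$. Hence $|F^{\circ m}(z)|\ge cm^{-1/k}$ for some $c>0$, and $0\notin L$. Next, $\xi_{m+1}=E_m\circ\xi_m$, where $E_m(\xi):=(m+1)^{1/k}F(m^{-1/k}\xi)$ satisfies
\begin{equation}\label{euler}
E_m=\id+\tfrac1mZ+O(m^{-1-1/k})=\Phi_{\log(1+1/m)}+O(m^{-1-1/k}).
\end{equation}
These estimates hold uniformly on bounded sets, together with their first derivatives. Thus $\xi_m$ is a bounded Euler scheme for $Z$ in the time $\log m$. If $\xi_{m_j}\to h$ on $O$, then the Arzel\`a--Ascoli theorem shows that $\Phi_\tau\circ h$ exists for all $\tau\in\R$ and is the limit of $\xi_{\lfloor e^\tau m_j\rfloor}$. In particular the maps $\Phi_\tau\circ h$ are uniformly bounded, and $L$ is invariant under the real flow. By Montel's theorem, every point of $L$ is $h(z)$ for such a limit map $h$.

Call $\C v$ a {\sl characteristic line} if $X(v)=\lambda v$ for some $\lambda\in\C$. Along a trajectory $t(\tau)v$ on such a line, $t^{-k}=-k\lambda+ce^{-\tau}$ for a constant $c$. If $c\ne0$, a complete trajectory tends to $0$ as $\tau\to-\infty$. Consequently
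\begin{equation}\label{lines}
\text{every point of $L$ on a characteristic line is a zero of $Z$.}
\end{equation}
If all lines were characteristic, we would have $X(\xi)=-P(\xi)\xi/k$, and $L$ would lie in $\{P=1\}$, which consists of periodic leaves. So there are finitely many characteristic lines and finitely many zeros of $Z$. Off these lines, $X$ and $Z$ are linearly independent.

\smallskip
{\em Step 2: $L$ contains a zero of $Z$.} Suppose not. By \eqref{lines}, $X$ and $Z$ form a frame on a compact neighborhood $Q$ of $L$. For $v\in\C^2$ and large $m$, write $d\xi_m(z)v=a_mX+b_mZ$. By \eqref{frame} and \eqref{euler},
\[
(a_{m+1},b_{m+1})=\big(\tfrac m{m+1}a_m,\ b_m\big)+O\big(m^{-1-1/k}(|a_m|+|b_m|)\big).
\]
Take $m_0$ large and choose $v$ with $(a_{m_0},b_{m_0})=(0,1)$. The errors are summable, so $|b_m|\ge1/2$ for all $m\ge m_0$.

Let $\xi=h(z)$ be a recurrent point of the flow on $L$, and put $c(t):=h(z+tv)$. Then $c'(0)\ne0$. The maps $\Phi_\tau\circ c$, $\tau\in\R$, are uniformly bounded on a disc and send $0$ into $L$. On a smaller disc they therefore take values in $Q$ and have uniformly bounded derivatives. If $c'=aX+bZ$, then the $X$-component of $(\Phi_\tau\circ c)'$ is $e^{-\tau}a$. Letting $\tau\to-\infty$, we get $a\equiv0$. So $c$ parametrizes a piece of the complex trajectory of $\xi$. It follows that $\gamma(\tau):=\Phi_\tau(\xi)$ extends to a bounded holomorphic solution of $\dot\gamma=Z(\gamma)$ on a strip $|\Im\tau|<\rho$.

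We now close up this trajectory. The flows of $X$ and $Z$ give local coordinates at $\xi$. By recurrence, we can therefore find $T,t_0\in\C$ with $\gamma(T)=\exp(t_0X)(\xi)$, where $\Re T\ge1$ and both $t_0$ and $\Im T$ are as small as we wish. Put
\[
t_1:=\frac{t_0}{1-e^{-T}},\qquad\gamma_1(\tau):=\exp(e^{-\tau}t_1X)(\gamma(\tau)).
\]
The map $\gamma_1$ is defined and bounded on the half-strip $\Pi:=\{\Re\tau>-1,\ |\Im\tau|<\rho\}$. By \eqref{frame} it is a trajectory of $Z$, and $\gamma_1(T)=\gamma_1(0)$. Hence $\gamma_1(\tau+T)=\gamma_1(\tau)$ whenever $\tau,\tau+T\in\Pi$. Since $\gamma_1-\gamma\to0$ as $\tau\to+\infty$, the accumulation points of $\gamma_1$ along the positive real axis lie in $L$.

If $T$ is real, then $\gamma_1(0)\in L$, so $\gamma_1$ is not constant. As $\gamma_1(\Pi)\subset\Per_T$, the point $\gamma_1(0)$ lies on a periodic leaf, which we have excluded. If $T$ is not real, then $\gamma_1$ descends to the image of the convex set $\Pi$ in $\C/T\Z\simeq\C^*$. Because $|\Im T|<\rho$, this image contains a neighborhood of the end approached by the positive real axis. By Riemann's removable singularity theorem, $\gamma_1(\tau)$ converges as $\tau\to+\infty$. Its limit is a zero of $Z$ in $L$, again a contradiction.

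\smallskip
{\em Step 3: $L$ is a single point.} Let $\xi_*\in L$ be a zero of $Z$. Choose linear coordinates $(x,y)$ with $\xi_*=(1,0)$, and put $s=y/x$. Near $\xi_*$ the field $Z$ reads
\[
\dot x=-(x-1)+O(|x-1|^2+|s|),\qquad\dot s=x^k\chi(s),
\]
where $\chi\not\equiv0$ is a polynomial with $\chi(0)=0$. Let $\beta:=\chi'(0)$ and $Q:=\{|x-1|\le\eps,\ |s|\le\eps^2\}$, with $\eps$ so small that $Q$ contains no other zero. Write $(x_m,s_m)$ for $\xi_m(z)$. By \eqref{euler}, for small $\eps$ and large $m$,
\begin{equation}\label{trap}
\xi_m(z)\in Q\ \Longrightarrow\ |x_{m+1}-1|<\eps .
\end{equation}

If $\Re\beta<0$, then also $|s_{m+1}|<\eps^2$. The sequence is then eventually trapped in $Q$ for every small $\eps$, so $L=\{\xi_*\}$. If $\beta\in i\R\setminus\{0\}$, then $Z$ is linearizable at $\xi_*$ by Poincar\'e's theorem \cite{Ar}, since the ratio of its eigenvalues $-1$ and $\beta$ is not real. Then $\xi_*$ lies on a periodic leaf, which we have excluded.

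In the remaining cases suppose that $L\ne\{\xi_*\}$, and take $\eps$ so small that $L\not\subset Q$. We argue as in the Butler--McGehee lemma. Choose $m_j'\to\infty$ with $\xi_{m_j'}(z)\to\xi_*$, and let $m_j$ be the time of the last entry into $Q$ before $m_j'$. We may assume that $\xi_{m_j}(z)\to\xi\in L\cap\partial Q$. The trajectory of $\xi$ cannot reach $\xi_*$ in finite time, so $m_j'/m_j\to\infty$. Hence the forward trajectory of $\xi$ stays in $Q$, and $s\ne0$ along it by \eqref{lines}. This is impossible if $\Re\beta>0$, because $|s|$ would grow exponentially.

Thus $\beta=0$ and $\chi(s)=\kappa s^{p+1}+\cdots$ with $\kappa\ne0$ and $p\ge1$. The function $W:=-1/(p\kappa s^p)$ satisfies $\dot W=1+O(\eps)$ on $Q\setminus\{s=0\}$. Let $W^0$ be the value of $|W|$ on $|s|=\eps^2$, and fix $\tau>0$ with $\Re W(\Phi_\tau(\xi))>W^0$. Put $W_m:=W(s_m)$ and $m_0:=\lfloor e^\tau m_j\rfloor$ with $j$ large. Then $\xi_{m_0}(z)\in Q$, $\Re W_{m_0}>W^0$, and $W_{m_0}$ is bounded independently of $j$. We claim that
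\[
|W_{m+1}-W_m-1/m|<1/(2m)\qquad\text{for all }m\ge m_0 .
\]
If this holds for the indices before $m$, then $\Re W_m>W^0$ and $W_m=O(\log m)$, and $\xi_m(z)\in Q$ by \eqref{trap}. Now \eqref{euler} gives
\[
W_{m+1}-W_m=\frac{1+O(\eps)}m+O(m^{-1-1/k}\log^2m),
\]
and the claim follows by induction. So the sequence never leaves $Q$ after time $m_0$, contrary to $L\not\subset Q$.

\smallskip
We have shown that, for every $z\in O$, the sequence $\xi_m(z)$ converges to one of the finitely many zeros of $Z$ in $\C^2\setminus\{0\}$. The limit is holomorphic in $z$ by Vitali's theorem, and hence constant. This is (2).
\end{proof}

\section{Applications and examples}\label{s6}

\subsection{Leaves in the level set of a polynomial}
Let $P\not\equiv0$ be a homogeneous polynomial of degree $k\ge1$ on $\C^n$, and let $A$ be a diagonal matrix with entries in $i\Z$. Consider
\begin{equation}\label{XPA}
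X(\xi):=P(\xi)A\xi-\tfrac1k\big(P(\xi)+dP_\xi(A\xi)\big)\xi .
\end{equation}

\begin{lemma}\label{level}
For the field \eqref{XPA}, every connected component of
\[
M_A:=\{\xi:\ P(\xi)=1\text{ and }P(e^{\tau A}\xi)\ne0\text{ for all }\tau\in\R\}
\]
is a periodic leaf.
\end{lemma}

\begin{proof}
Euler's identity gives $dP(X)=-P^2$ and $dP(Z)=P-P^2$. The only solutions of $\dot u=u-u^2$ that are periodic in real time are $0$ and $1$. So $P$ takes only these two values on $\Per_T$. On $\{P=1\}$ we have $Z(\xi)=A\xi-\frac1kdP_\xi(A\xi)\xi$, whose flow is
\[
\Phi_\tau(\xi)=P(e^{\tau A}\xi)^{-1/k}e^{\tau A}\xi .
\]
If $\xi\notin M_A$, this trajectory reaches infinity in finite time. If $\xi\in M_A$, it is multiplied by a fixed $k$-th root of unity each time $\tau$ increases by $2\pi$. Thus $M_A=\Per_T\cap\{P=1\}$ for $T=2\pi k$. This set is open and closed in $\Per_T$, and it is open in the smooth hypersurface $\{P=1\}$.
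\end{proof}

\subsection{New Fatou components in dimension two}

\begin{proof}[Proof of Corollary~\ref{answer}]
By Theorems~\ref{jets} and~\ref{main}, it suffices to realize each $S$ as a periodic leaf. The disc is given by Example~\ref{ex}. The components of $\{P=1\}$ are given by Lemma~\ref{level} with $A=0$.

For $0\le r<1$ take
\[
P=(x-y)(y-r^2x),\qquad A=\operatorname{diag}(0,i).
\]
With $s=y/x$, the equation $P=1$ becomes $x^2(1-s)(s-r^2)=1$, and $e^{\tau A}$ rotates $s$. The part of this curve over $r^2<|s|<1$ is open and closed in $M_A$. It is an unbranched double cover, and it is connected because $(1-s)(s-r^2)$ has winding number one along the circles of this region. So it is biholomorphic to $\{r<|t|<1\}$. This gives all annuli and, for $r=0$, the punctured disc.

For $g\ge1$ let $P=xy(x-y)^{2g-1}$, so that $k=2g+1$. The curve $\{P=1\}$ is a cyclic cover of degree $k$ of the sphere minus three points. The multiplicities $1,1,k-2$ are prime to $k$, so the curve is connected and has three punctures. Its Euler characteristic is $-k$, and hence its genus is $g$.

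Finally, let $S$ be hyperbolic. Every holomorphic map from $\C^2$ or $\C\times\C^*$ to $S$ is constant, so $\C\times S$ is biholomorphic to neither. If $S'$ is also hyperbolic, a biholomorphism $\C\times S\to\C\times S'$ and its inverse send the lines $\C\times\{\zeta\}$ into such lines. They therefore induce a biholomorphism $S\to S'$. In particular, annuli of different moduli give different domains.
\end{proof}

\subsection{Purely imaginary directors}
Let $n=2$ and $X(v)=\lambda v$ with $v\ne0$ and $\lambda\ne0$. The {\sl director} of $[v]$ is the eigenvalue $\alpha$ of $\frac1k(\lambda^{-1}dX_v-\id)$ on $\C^2/\C v$. Hakim's theory provides basins when $\Re\alpha>0$ (see \cite{AR}). Theorem~\ref{main} covers the borderline case with $\alpha\ne0$.

\begin{corollary}
Let $F$ be an automorphism of $\C^2$ of the form \eqref{F} with a director $\alpha\in i\R\setminus\{0\}$. Then $F$ has at least $k$ attracting Fatou components, each biholomorphic to $\C\times\D$ or to $\C^2$.
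\end{corollary}

\begin{proof}
The field $Z$ has $k$ zeros on $\C v\setminus\{0\}$, each with eigenvalues $-1$ and $-\alpha$. By Poincar\'e's theorem, each lies on a periodic leaf with $T=2\pi/|\alpha|$, as a fixed point of a non-trivial circle action. Such a leaf is $\D$ or $\C$ and contains no other fixed point. So the $k$ leaves are disjoint, and by \eqref{asym} their basins are disjoint too.
\end{proof}

\subsection{An example in every dimension}
Take $P=\prod_{j=2}^n(z_1-z_j)$ and $A=\operatorname{diag}(0,i,\dots,i)$. The part of $\{P=1\}$ over the polydisc $\{|z_j/z_1|<1,\ j\ge2\}$ is open and closed in $M_A$. It is an unbranched cover of the polydisc, so each of its components is a polydisc. Hence, for every $n\ge2$, some automorphism of $\C^n$ has an attracting Fatou component biholomorphic to $\C\times\D^{n-1}$.

\subsection{Examples with no periodic leaves}
In Example~\ref{ex} let $b\in\C\setminus(1/4,\infty)$. Periodic points still lie on the lines $x=0$ and $x=1$. The M\"obius flows on these lines are non-trivial and not elliptic, so there is no periodic leaf. By Theorem~\ref{converse}, on any ball where $|F^{\circ m}|=O(1/m)$ uniformly, all orbits are tangent to one direction. Thus the condition $b>1/4$ in Example~\ref{ex} is sharp.

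Theorem~\ref{converse} does not cover components with slower convergence, or fixed points that are not tangent to the identity. We do not know whether every attracting Fatou component of an automorphism of $\C^2$ is a product of $\C$ with a Riemann surface.

\end{document}
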